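\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}[section]
\newcommand\bR{\mathbb R}
\newcommand\bT{\mathbb T}
\newcommand\ep{\varepsilon}
\newcommand\cX{\mathcal X}
\newcommand\cV{\mathcal V}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cN{\mathcal N}
\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}
\newcommand\cW{\mathcal W}
\newcommand\cY{\mathcal Y}
\newcommand\tD{\widetilde D}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\erf{\operatorname{erf}}
\newcommand\artanh{\operatorname{artanh}}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}

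\title[Magnetic stabilization of boundary layers]{A sharp threshold for the magnetic stabilization of Prandtl boundary layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional incompressible MHD system on the half plane, with a no-slip, perfectly conducting wall and with viscosity and resistivity of the same small order. We determine how strong a uniform tangential magnetic field has to be for an unsteady concave shear boundary layer to be stable in Sobolev spaces. The answer depends on one number: the ratio of the shear at the wall to the shear at the height where the velocity is twice the Alfv\'en speed. If this ratio exceeds a universal constant, defined by an Airy equation, the layer is nonlinearly stable and the Prandtl ansatz holds in $L^\infty$. If it is smaller, linear perturbations can be amplified by more than any power of the Reynolds number. The stable range contains layers of arbitrarily large Alfv\'en number.
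\end{abstract}

\maketitle

\section{Introduction and main result}

An incompressible conducting fluid with large hydrodynamic and magnetic Reynolds numbers obeys the magnetohydrodynamics (MHD) system
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\partial_t\mathbf u+(\mathbf u\cdot\nabla)\mathbf u-(\mathbf H\cdot\nabla)\mathbf H+\nabla p=\mu\ep\Delta\mathbf u,\\
&\partial_t\mathbf H+(\mathbf u\cdot\nabla)\mathbf H-(\mathbf H\cdot\nabla)\mathbf u=\nu\ep\Delta\mathbf H,\qquad \nabla\cdot\mathbf u=\nabla\cdot\mathbf H=0.
\end{aligned}\right.
\end{equation}
Here $\mathbf u$ is the velocity, $\mathbf H=(h_1,h_2)$ the magnetic field and $p$ the total pressure. The constants $\mu,\nu>0$ are fixed, and $0<\ep\le1$. We take $x\in\bT=\bR/2\pi\mathbb Z$, $y>0$, and impose the no-slip and perfectly conducting conditions
\begin{equation}\label{bc}
\mathbf u|_{y=0}=\mathbf 0,\qquad(\partial_yh_1,h_2)|_{y=0}=\mathbf 0 .
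\end{equation}
According to Prandtl's ansatz, as $\ep\to0$ a solution consists of an ideal MHD flow and a boundary layer of width $\sqrt\ep$. We ask how much magnetic field is needed for this to hold in finite regularity.

We first recall what is known. Without magnetic field, the Prandtl equations are well-posed for monotone data, cf.~\cite{OS}, and the ansatz holds for analytic data \cite{SC}. It is unstable in Sobolev spaces. Grenier \cite{G} proved this for profiles with an inviscid instability, and Grenier--Guo--Nguyen \cite{GGN} constructed the viscous Tollmien--Schlichting waves, which destabilize even concave profiles. Concave shear layers are stable in Gevrey classes by G\'erard-Varet--Maekawa--Masmoudi \cite{GMM}.

A tangential magnetic field improves the situation, cf.~\cite{GP}. Liu--Xie--Yang \cite{LXY1} proved that the MHD boundary layer equations are well-posed in Sobolev spaces whenever the tangential field does not vanish, and Huang--Liu--Yang \cite{HLY} proved the same for compressible heat-conducting fluids. These results put no restriction on the size of the velocity. The ansatz itself was justified in \cite{LXY2}, and by Li--Xie \cite{LX} for variable density; see \cite{LYZ1} for steady flows. In \cite{LXY2,LX} the layer vanishes initially and the time is short, so the results do not reach layers in which the fluid is much faster than the Alfv\'en waves. For such layers the conserved energy of the ideal linearized system has no sign, and a magnetic field may even destabilize an ideal shear flow, cf.~\cite{K,CM}. Ideal linear stability for slowly varying monotone shears is studied in \cite{Li}. For viscous flows, Velikhov \cite{V} predicted by formal asymptotics that a moderate parallel field stabilizes the Poiseuille flow of a perfect conductor. In the Prandtl--Hartmann regime, on the other hand, a transverse field does not remove the Tollmien--Schlichting waves \cite{LYZ2}.

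In this paper we answer the question for concave shear layers in a uniform field. Normalize the outer velocity to $1$, and let
\begin{equation}\label{shear}
\mathbf u^s=\big(U(t,Y),0\big),\qquad\mathbf H^s=(H,0),\qquad Y=y/\sqrt\ep,
\end{equation}
where the constant $H>0$ is the Alfv\'en speed. A prime denotes $\partial_Y$. We assume that $U$ is smooth on $[0,T]\times[0,\infty)$ and that
\begin{equation}\label{assU}
\left\{\begin{aligned}
&\partial_tU=\mu U'',\quad U(t,0)=0,\quad U(t,\infty)=1,\qquad U'>0,\qquad U''<0\ \text{ for }Y>0,\\
&U'\le Ce^{-Y/C},\qquad|\partial_Y^jU|\le C_j(1+Y)^{C_j}U'\quad(j\ge2).
\end{aligned}\right.
\end{equation}
Then \eqref{shear} solves both \eqref{mhd}--\eqref{bc} and the MHD boundary layer equations, without external force. The linearized system for the perturbation $\mathbf z=(\mathbf v,\mathbf b)$ is
\begin{equation}\label{lin}
\left\{\begin{aligned}
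&\partial_t\mathbf v+U\partial_x\mathbf v-H\partial_x\mathbf b+\ep^{-1/2}U'v_2\,\mathbf e_1+\nabla p=\mu\ep\Delta\mathbf v+\mathbf f_1,\\
&\partial_t\mathbf b+U\partial_x\mathbf b-H\partial_x\mathbf v-\ep^{-1/2}U'b_2\,\mathbf e_1=\nu\ep\Delta\mathbf b+\mathbf f_2,\qquad\nabla\cdot\mathbf v=\nabla\cdot\mathbf b=0,
\end{aligned}\right.
\end{equation}
with the boundary conditions \eqref{bc}. The sources $\mathbf f=(\mathbf f_1,\mathbf f_2)$ are divergence-free and tangent to the wall.

Two numbers enter the result. For $H<1/2$ put
\begin{equation}\label{Gamma}
\Gamma(t):=\frac{U'(t,0)}{U'(t,Y_H)},\qquad\text{where }U(t,Y_H)=2H,
\end{equation}
and for $H\ge1/2$ put $\Gamma(t):=\infty$. Next, let $\Theta_\zeta$ be the solution of
\begin{equation}\label{airy}
i\frac{d^2\Theta_\zeta}{ds^2}+(s-\zeta)\Theta_\zeta=1\quad(s>0),\qquad\Theta_\zeta(0)=\Theta_\zeta(\infty)=0,
\end{equation}
and define the universal constant
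\begin{equation}\label{Gstar}
\Gamma_*:=\frac1\pi\sup_{\zeta\in\bR}\int_0^\infty\Big|\frac{d\Theta_\zeta}{ds}\Big|^2ds .
\end{equation}
Lemma \ref{lem-airy} shows that $1<\Gamma_*<\infty$. Our main result is the following.

\begin{thm}\label{main}
Let $\mu,\nu,H,T>0$, and let $U$ satisfy \eqref{assU}.
\begin{enumerate}
\item Suppose that $\Gamma(t)>\Gamma_*$ for all $t\in[0,T]$. Then there are $C,\delta>0$, independent of $\ep$, such that the solutions of \eqref{lin} satisfy
\begin{equation}\label{lin-est}
\sup_{[0,T]}\|\mathbf z\|_{L^2}^2+\ep\int_0^T\|\nabla\mathbf z\|_{L^2}^2dt\le C\|\langle\partial_x\rangle^{1/2}\mathbf z(0)\|_{L^2}^2+C\int_0^T\|\mathbf f\|_{L^2}^2dt .
\end{equation}
Moreover, let $\mathbf z_0=(\mathbf v_0,\mathbf b_0)$ be divergence-free, with $\mathbf v_0=\mathbf 0$ and $b_{0,2}=0$ on the wall, and let $\|\mathbf z_0\|_{H^2}\le\delta\ep$. Then the solution of \eqref{mhd}--\eqref{bc} with initial data $(\mathbf u^s,\mathbf H^s)(0)+\mathbf z_0$ has the form $(\mathbf u^s,\mathbf H^s)+\mathbf z$, where
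\begin{equation}\label{nonlin-est}
\sup_{[0,T]}\big(\|\mathbf z\|_{L^2}+\sqrt\ep\,\|\mathbf z\|_{L^\infty}\big)\le C\|\mathbf z_0\|_{H^2}.
\end{equation}
In particular, the Prandtl ansatz holds in $L^\infty$ with error $O(\sqrt\ep)$.
\item Suppose that $\Gamma(t_0)<\Gamma_*$ for some $t_0\in(0,T]$. Then for each large integer $k$ there is $\ep_k\sim(k\log k)^{-2}$ with the following properties. For $\ep=\ep_k$, the homogeneous system \eqref{lin} frozen at $t_0$ has a normal mode with wave number $k$ and growth rate
\[
\re\lambda\sim k^{2/3}\sim\ep^{-1/3}|\log\ep|^{-2/3}.
\]
The solution operator $\mathcal S_k(t,s)$ of the unfrozen system, restricted to this wave number, satisfies
\begin{equation}\label{growth}
\lim_{k\to\infty}\ep_k^{\,j}\sup_{0\le s\le t_0}\|\mathcal S_k(t_0,s)\|_{L^2\to L^2}=\infty\qquad\text{for every }j.
\end{equation}
\end{enumerate}
\end{thm}

\begin{coro}\label{coro}
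Let $U_L(t,Y)=\erf\big(Y/\sqrt{4\mu(t+L)}\big)$, $L>0$, be the Stokes layer.
\begin{enumerate}
\item For every $T$, the layer $U_L$ is stable in the sense of Theorem \ref{main} if $H>H_*$, and unstable if $0<H<H_*$, where $H_*=\frac12\erf\sqrt{\log\Gamma_*}\in(0,\frac12)$.
\item For every $H\in(0,\frac12)$, however small, and every $T$, the layer $HU_1+(1-H)U_L$ is stable when $L$ is large.
\end{enumerate}
\end{coro}

\begin{remark}
The threshold does not depend on $\mu/\nu$. Summing the power series solutions of \eqref{airy} gives $\Gamma_*\approx1.22$ and $H_*\approx0.23$; these decimals are not certified and are not used below. Part (2) shows that the non-degeneracy condition of \cite{LXY1,HLY}, which suffices for the boundary layer equations, does not suffice for stability in the full system. The instability is proved at the linear level. We do not treat the case $\min\Gamma=\Gamma_*$, layers depending on $x$, or compressible fluids.
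\end{remark}

\begin{remark}
The mechanism is as follows. A wave of speed $c$ is absorbed at the two critical layers $U=c\pm H$. Absorption at the upper layer damps it, and absorption at the lower layer amplifies it. Each rate is proportional to $|P|^2/U'$, where $P$ is the amplitude of the total pressure. We show in Lemma \ref{lem-key} that concavity makes the upper layer dominate at all wavelengths. When the lower layer touches the wall, however, the no-slip condition increases its absorption by a factor of up to $\Gamma_*$. The upper layer is then at $U=2H$.
\end{remark}

In Section \ref{transformed} we transform \eqref{lin} into a system for a single Fourier mode, and prove stability and instability for that system. Theorem \ref{main} and Corollary \ref{coro} are deduced in Section \ref{original}.

\section{Stability and instability of the transformed system}\label{transformed}

The main difficulty is that no positive energy is available. We shall use an energy inequality with one large remainder, a flux between the two families of Alfv\'en waves, and show that this flux is small compared with the dissipation.

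\subsection{Transformation and preliminaries}

Let $k\ge1$ and $\alpha=\sqrt\ep\,k$. From now on $k$ and $\alpha>0$ are independent parameters. Write
\[
\mathbf v\pm\mathbf b=e^{ikx}(\phi_\pm',-i\alpha\phi_\pm),\qquad\mathbf f_1\pm\mathbf f_2=e^{ikx}(g_\pm',-i\alpha g_\pm),\qquad p=e^{ikx}P,
\]
and multiply all these functions by $e^{-\gamma t}$, $\gamma\ge0$. Set
\[
L_\pm=\partial_t+\gamma+ik(U\mp H),\quad\Delta_\alpha=\partial_Y^2-\alpha^2,\quad(N\phi)_\pm=m\phi_\pm+n\phi_\mp,\quad m=\tfrac{\mu+\nu}2,\quad n=\tfrac{\mu-\nu}2 .
\]
Then \eqref{lin} becomes
\begin{equation}\label{sys}
\left\{\begin{aligned}
&L_\pm\phi_\pm'-\Delta_\alpha(N\phi')_\pm-ikU'\phi_\mp+ikP=g_\pm',\\
&L_\pm\phi_\pm-\Delta_\alpha(N\phi)_\pm-ikW=g_\pm,\qquad W:=-P'/\alpha^2,\\
&\phi_\pm=(\phi_++\phi_-)'=(\phi_+-\phi_-)''=0\quad\text{at }Y=0 .
\end{aligned}\right.
\end{equation}
Differentiating the second equation and subtracting the first gives
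\begin{equation}\label{PW}
P'=-\alpha^2W,\qquad W'=U'(\phi_++\phi_-)-P .
\end{equation}
Since $P,W\in L^2(\bR_+)$, it follows that
\begin{equation}\label{tail}
(P-\alpha W)(Y)=\alpha\int_Y^\infty e^{-\alpha(\tilde Y-Y)}\,U'(\phi_++\phi_-)\,d\tilde Y .
\end{equation}

We use the good unknowns of Liu--Xie--Yang \cite{LXY1}, which are the linearized form of the stream function coordinates in \cite{LXY1,HLY}:
\[
F=\frac{\phi_+-\phi_-}{2H},\qquad r_\pm=\phi_\pm'-U'F .
\]
With $G=(g_+-g_-)/2H$, they satisfy
\begin{equation}\label{good}
\left\{\begin{aligned}
&L_\pm F-\nu\Delta_\alpha F=ik\phi_\mp+G,\qquad L_\pm r_\pm-\Delta_\alpha(Nr)_\pm+ikP=f_\pm,\\
&2HF'=r_+-r_-,\qquad F=r_++r_-=(r_+-r_-)'=0\quad\text{at }Y=0,
\end{aligned}\right.
\end{equation}
where $f_\pm=g_\pm'-U'G-\nu U'\Delta_\alpha F-(\partial_tU')F+\mu\Delta_\alpha(U'F)$.

Let $\cX=H_0^1(\bR_+)^2$, and set
\[
\|\phi\|_\cX^2=\|\phi'\|_{L^2}^2+\alpha^2\|\phi\|_{L^2}^2,\qquad\|\phi\|_\cV^2=\|\phi''\|_{L^2}^2+(1+\alpha^2)\|\phi\|_\cX^2 .
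\]
The constants in $\lesssim$ and $\sim$ never depend on $k$ or $\alpha$. Hardy's inequality gives
\begin{equation}\label{hardy}
\|r\|_{L^2}\sim\|\phi'\|_{L^2},\qquad\|r\|_{H^1}\sim\|\phi'\|_{H^1},\qquad\|f\|_{L^2}\lesssim\|g\|_\cX+\|\phi\|_\cV .
\end{equation}
After eliminating the pressure, \eqref{sys} reads
\begin{equation}\label{abs}
(\partial_t+\gamma+\cA+ik\cB(t))\phi=g\quad\text{in }\cX .
\end{equation}
Here $\cA\ge0$ is the self-adjoint Stokes operator given by the dissipative terms, its domain lies in $H^3$, and
\[
\langle\cB\phi,\psi\rangle_\cX=\sum_\pm\int_0^\infty\big[(U\mp H)(\phi_\pm'\bar\psi_\pm'+\alpha^2\phi_\pm\bar\psi_\pm)-U'\phi_\mp\bar\psi_\pm'\big]dY .
\]
By Hardy's inequality, $\cB$ and its time derivatives are bounded uniformly in $\alpha$. Solutions are understood in $H^1_t\cX\cap L^2_tD(\cA)$; rougher initial data are included by density. They satisfy the elementary estimate
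\begin{equation}\label{basic}
\frac d{dt}\|\phi\|_\cX^2+2\gamma\|\phi\|_\cX^2+C^{-1}\|\phi\|_\cV^2\le Ck\|\phi\|_\cX^2+2\|g\|_\cX\|\phi\|_\cX .
\end{equation}

\subsection{Stability and instability results}

\begin{thm}\label{thm-stable}
If $\Gamma>\Gamma_*$ on $[0,T]$, then for all $k\ge1$ and $\alpha>0$ the solutions of \eqref{abs} with $\gamma=0$ satisfy
\[
\sup_{[0,T]}\|\phi\|_\cX^2+\int_0^T\|\phi\|_\cV^2dt\lesssim k\|\phi(0)\|_\cX^2+\int_0^T\|g\|_\cX^2dt .
\]
\end{thm}

\begin{thm}\label{thm-unstable}
Let $\Gamma(t_0)<\Gamma_*$ and $t_0\in(0,T]$. For every large $k$ there is $\alpha=\alpha_k\sim1/\log k$ such that $-\cA-ik\cB(t_0)$ has an eigenvalue with real part $\sim k^{2/3}$. Moreover, the solution operator of \eqref{abs} with $\gamma=0$ satisfies $k^{-j}\sup_{s\le t_0}\|\mathcal S_k(t_0,s)\|_{\cX\to\cX}\to\infty$ for every $j$.
\end{thm}

\subsection{Auxiliary lemmas}

We begin with the critical layer profiles, which are classical, cf.~\cite{DR}. Let
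\[
S(s)=i\int_0^\infty e^{-i\tau s-\tau^3/3}d\tau,\qquad A(s)=\operatorname{Ai}(e^{i\pi/6}s).
\]
Then $iS_{ss}+sS=1$ and $iA_{ss}+sA=0$. Since $\operatorname{Ai}$ has only negative zeros, $A(-\zeta)\ne0$ for $\im\zeta\ge0$. For these $\zeta$ the solution of \eqref{airy} is
\[
\Theta_\zeta(s)=S(s-\zeta)-B_\zeta(s),\qquad B_\zeta(s)=S(-\zeta)A(s-\zeta)/A(-\zeta).
\]

\begin{lemm}\label{lem-airy}
In each horizontal strip, $\partial_s^j(S-s^{-1})=O(|s|^{-4-j})$ at infinity. There is a primitive $\Sigma$ of $S$ with $\Sigma(s)=\log(s-i0)+O(|s|^{-3})$ as $s\to\pm\infty$. For $j\le2$ and $s\ge0$ we have $|\partial_s^jB_\zeta|\lesssim e^{-s/2}$, uniformly for $\zeta$ real or in a compact subset of the upper half plane. The function
\[
K(\zeta):=\lim_{s\to\infty}\Big(\int_0^s\Theta_\zeta-\log s\Big)=-\Sigma(-\zeta)-\int_0^\infty B_\zeta
\]
is holomorphic near $\{\im\zeta\ge0\}$. On the real axis,
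\[
\re K=-\log(1+|\zeta|)+O(1),\qquad\sup\im K=\pi\Gamma_*,\qquad\lim_{\zeta\to-\infty}\im K=0 .
\]
Finally, $1<\Gamma_*<\infty$.
\end{lemm}

\begin{proof}
The expansion of $S$ follows by integration by parts. On $\bR$, $\re S$ is odd and $\int\im S=\pi$, which gives the expansion of $\Sigma$. The standard relation $\operatorname{Ai}'(z)/\operatorname{Ai}(z)=-z^{1/2}(1+o(1))$, valid as $z\to\infty$ in closed sectors avoiding the negative axis \cite{Ol}, gives
\[
A_s/A=-e^{\pm i\pi/4}|s|^{1/2}(1+o(1))\qquad\text{as }s\to\pm\infty .
\]
Hence $|\partial_s^jB_\zeta|\lesssim\langle\zeta\rangle^{-1}\langle s-\zeta\rangle^{j/2}e^{-s}$. It also follows that $K(\zeta)=-\log|\zeta|+o(1)$ as $\zeta\to-\infty$, and that
\[
K(\zeta)=-\log\zeta+i\pi+e^{i\pi/4}\zeta^{-3/2}(1+o(1))\qquad\text{as }\zeta\to+\infty .
\]
Thus $\pi<\sup\im K<\infty$. For real $\zeta$, multiplying \eqref{airy} by $\bar\Theta_\zeta$ and integrating the imaginary part gives $\im K=\int|\partial_s\Theta_\zeta|^2$.
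\end{proof}

Next, fix $\vartheta\in(0,1)$ with $m^2(1-\vartheta^2)>n^2$. We call $V=V(w)\in C^\infty[0,1]$ \emph{admissible} if $V(0)=0$ and $|V|\le\vartheta H$, and we define the flux
\[
\cQ_V(t)=\int_0^\infty\big(1-V_w(U)\big)U'P\bar F\,dY .
\]

\begin{lemm}\label{lem-energy}
For admissible $V$ there are a quadratic form $E\sim\|\phi\|_\cX^2$ and constants $C,\gamma_0$ such that, for $\gamma\ge\gamma_0$,
\[
\frac{dE}{dt}+\gamma E+C^{-1}\|\phi\|_\cV^2\le C\|g\|_\cX\|\phi\|_\cX+Ck|\cQ_V| .
\]
The same holds if $U$ is frozen in time.
\end{lemm}

\begin{proof}
Let $\omega_\pm=H\mp V(U)$ and $E=\sum_\pm\int\omega_\pm(|r_\pm|^2+\alpha^2|\phi_\pm|^2)$. Multiply the equation for $r_\pm$ by $\omega_\pm\bar r_\pm$, and $\eqref{sys}_2$ by $\alpha^2\omega_\pm\bar\phi_\pm$. The pressure terms add up to
\[
ik\sum_\pm\int\omega_\pm(P\bar r_\pm+P'\bar\phi_\pm)=-ik\sum_\pm\int P(\omega_\pm U'\bar F+\omega_\pm'\bar\phi_\pm)=-2ikH\cQ_V .
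\]
The dissipative terms leave no boundary contribution, by \eqref{good} and $\omega_+(0)=\omega_-(0)$. The form $\re\sum\omega_\pm(N\xi)_\pm\bar\xi_\pm=m\sum\omega_\pm|\xi_\pm|^2+2Hn\re\xi_+\bar\xi_-$ is uniformly positive by the choice of $\vartheta$. By \eqref{hardy}, the terms containing $f$ or derivatives of $\omega_\pm$ are bounded by $C(\|g\|_\cX+\|\phi\|_\cV)\|\phi\|_\cX$. Young's inequality completes the proof.
\end{proof}

If $H\ge1/\vartheta$, then $V(w)=w$ is admissible and the flux vanishes. We shall connect the given $H$ to $H_1=\max(H,1/\vartheta)$, and all estimates in Subsections \ref{sec-frozen}--\ref{sec-stable} are uniform for field strengths in $[H,H_1]$. Under the hypothesis of Theorem \ref{thm-stable}, we can fix $H_0<\min(H,1/2)$ for which that hypothesis still holds. By compactness and strict concavity there is then $\theta_0>0$ such that, for all $t$ and $y_1,y_2\ge0$,
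\begin{equation}\label{ratio}
U(y_2)-U(y_1)\ge2H_0\quad\Longrightarrow\quad\frac{U'(y_1)}{U'(y_2)}\ge1+\theta_0,\qquad\frac{U'(0)}{U'(y_2)}\ge\Gamma_*+\theta_0 .
\end{equation}

Finally we introduce a notation for harmless losses. Let $k$ be large, $\alpha\le k^\varsigma$ and $M=\alpha+\log k$. We write $a\preceq b$ if $a\le M^Cb$, with $C$ independent of $k,\alpha,\varsigma$. Only finitely many such $C$ occur. We fix $\varsigma\in(0,1/100)$ so small that $M^C\le k^{1/100}$ for all of them when $k$ is large.

For fixed $t$, let
\[
I=\{Y\ge0:1-U\ge k^{-2/3}\},\qquad I_\infty=\{Y\in I:1-U\le9k^{-2/3}\}.
\]
By \eqref{assU}, $|I|\lesssim\log k$, and
\begin{equation}\label{Ubounds}
1-U\preceq U'\preceq1-U,\qquad|\partial_Y^jU|\preceq U'\qquad\text{wherever }1-U\ge k^{-2/3}/2 .
\end{equation}
Indeed, $U'$ is decreasing, it changes by at most a bounded factor over a distance $M^{-C}$, and its integral beyond $C\log k$ is less than $1/k$.

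\subsection{The problem with frozen profile}\label{sec-frozen}

In this subsection $t$ is fixed and $\alpha\le k^\varsigma$. Norms are taken on $I$ unless stated otherwise. For a wave speed $c$ we set
\[
w_\pm=c\pm H,\qquad D=(U-w_+)(U-w_-).
\]
We consider $r_\pm,F,P\in H^1(I)$ and $W\in L^2(I)$ such that
\begin{equation}\label{frozen}
\left\{\begin{aligned}
&(U-w_\pm)r_\pm+P+k^{-1}\big(i(Nr)_\pm'+b_\pm\big)'=k^{-1}a_\pm,\\
&2HF'=r_+-r_-,\qquad F(0)=r_+(0)+r_-(0)=0,\\
&W=DF+e_1,\qquad P'=-\alpha^2W+e_2,\qquad(P-\alpha W)|_{I_\infty}=e_3 .
\end{aligned}\right.
\end{equation}
The errors are measured by
\[
\cR=k^{-8/15}\|r\|_{H^1}+k^{-5/6}\|a\|_{L^2}+k^{-1/2}\|b\|_{L^2}+\|e_1\|_{L^2}+\|e_2\|_{L^2}+\|e_3\|_{L^2(I_\infty)} .
\]
The point is that $8/15>1/2$, while the flux in Lemma \ref{lem-energy} is quadratic and carries one factor $k$.

\begin{prop}\label{prop-frozen}
Assume \eqref{ratio}. Uniformly for $c$ in bounded subsets of $\bR$, the solutions of \eqref{frozen} satisfy
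\[
\|P\|_{H^1}+\|(1-U)^2F\|_{L^1}\preceq\cR .
\]
\end{prop}

\begin{proof}
\textbf{Step 1.} We introduce an inviscid model. Each level $w=w_\pm$ is of one of three types.
\begin{enumerate}
\item[(a)] \emph{Wall level}: $|w|\le k^{-1/5}$. We put $\tilde w=0$ and $y_c=0$.
\item[(b)] \emph{Interior level}: $k^{-1/5}<w<1-k^{-2/3}/2$. We put $\tilde w=w$ and define $y_c$ by $U(y_c)=w$.
\item[(c)] Any other level. We put $\tilde w=w$.
\end{enumerate}
In cases (a) and (b) let $\sigma=U'(y_c)$ and $d=(m\sigma^2/k)^{1/3}$. In case (a) let $\zeta=w/d$. Define
\[
\cI P(Y)=\begin{cases}\displaystyle\frac{P(0)}\sigma\Big(\log\frac{U(Y)}d+K(\zeta)\Big)+\int_0^Y\frac{P-P(0)U'/\sigma}U&\text{in case (a)},\\[3mm]
\displaystyle\int_0^Y\frac P{U-\tilde w-i0}&\text{in cases (b), (c)}.\end{cases}
\]
Set $h=\tilde w_+-\tilde w_-=2H+O(k^{-1/5})$ and
\[
\cF P=\frac{\cI_-P-\cI_+P}h,\quad\tD=(U-\tilde w_+)(U-\tilde w_-),\quad\rho_\pm=|U-\tilde w_\pm|+1-U,\quad\rho=\rho_+\rho_- .
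\]
The weights $\rho_\pm$ are bounded and nonincreasing, and $\tilde\kappa:=|\tD|/\rho\le1$. Away from the zeros of $\tD$ we have $(\cF P)'=-P/\tD$. By \eqref{Ubounds}, $dY$ and $dU/(1-U)$ agree up to factors $M^C$. Hence
\begin{equation}\label{meas}
\big|\{Y\in I:|U-w_\pm|\le\tau\rho_\pm\}\big|\preceq\tau\qquad(\tau>0),
\end{equation}
and the same holds for $\tilde w_\pm$. In particular $\|\log\tilde\kappa\|_{L^2}\preceq1$. We split the integrals in $\cI_\pm$ at distance $1/k$ from $y_c$, and use the H\"older continuity of $P$ on the inner part. This gives
\begin{equation}\label{Fbound}
|\rho\,\cF P|(Y)\preceq(1+|\log\tilde\kappa(Y)|)\max_{[0,Y]}|P|+k^{-1/2}\|P'\|_{L^2(0,Y)} .
\end{equation}
The following claim, which does not use \eqref{ratio}, will be proved later.

\begin{claim}\label{claim1}
Define $s$ on $I$ and $\beta$ on $I_\infty$ by
\begin{equation}\label{model}
P'=-\alpha^2\tD\,\cF P+s,\qquad P-\alpha\tD\,\cF P=\beta .
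\end{equation}
Then $\|s\|_{L^2}+\|\beta\|_{L^2(I_\infty)}+\|\rho(F-\cF P)\|_{L^1}\preceq\cR_1:=\cR+k^{-1/18}\|P\|_{H^1}$.
\end{claim}

\textbf{Step 2.} Let $(F_0,P_0)$ be the solution of
\begin{equation}\label{hom}
F_0=\cF P_0,\qquad P_0'=-\alpha^2\tD F_0,\qquad P_0(0)=1 .
\end{equation}
This is the classical equation $(\tD F_0')'=\alpha^2\tD F_0$ of ideal MHD, cf.~\cite{K}, with matching rules at the zeros of $\tD$. In the variable $u$ given by $du=dY/|\tD|$ it reads $\partial_u^2F_0=\alpha^2\tD^2F_0$, and the potential decays exponentially as a zero of $\tD$ is approached. On either side of a zero, solutions therefore correspond bijectively to the pairs formed by the limit of $P_0$ and the finite part of $F_0$. So \eqref{hom} has a unique solution.

Let $P^*(Y)=\max_{[0,Y]}|P_0|$. Inserting \eqref{Fbound} in \eqref{hom} and absorbing the last term, we obtain
\begin{equation}\label{hombound}
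|P_0'|\preceq P^*,\qquad|\rho F_0|\preceq(1+|\log\tilde\kappa|)P^* .
\end{equation}
Let $I_\infty^\circ$ be the part of $I_\infty$ where $|U-\tilde w_\pm|\ge(1-U)/2$ for both signs. Then $|I_\infty^\circ|\succeq1$. The second claim, also proved later, contains the stability mechanism.

\begin{claim}\label{claim2}
We have $|P_0|\succeq P^*$ on $I$, and $|1-\alpha\tD F_0/P_0|\succeq1$ on $I_\infty^\circ$.
\end{claim}

\textbf{Step 3.} The Wronskian $\cW=P_0\,\cF P-F_0P$ vanishes at $Y=0$ and is continuous across the zeros of $\tD$, because the logarithms cancel. By \eqref{model},
\begin{equation}\label{wron}
\cW'=-F_0s,\qquad\Big(\frac P{P_0}\Big)'=\frac1{P_0}\Big(s-\alpha^2\tD\frac\cW{P_0}\Big).
\end{equation}
Since $\rho$ is nonincreasing, \eqref{hombound} and Claim \ref{claim2} give $|\rho\cW/P_0|\preceq\|s\|_{L^2}\preceq\cR_1$. Choose $Y_0\in I_\infty^\circ$ with $|\beta(Y_0)|\preceq\cR_1$. At this point
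\[
(1-\alpha\tD F_0/P_0)P=\beta+\alpha\tD\cW/P_0,
\]
so $|P(Y_0)|\preceq\cR_1$. Integrating the second identity in \eqref{wron} backwards, and using Claim \ref{claim2} again, we get $|P|\preceq\cR_1$ on $[0,Y_0]$. As $\cF P=(\cW+F_0P)/P_0$, equation \eqref{model} then yields $\|P\|_{H^1(0,Y_0)}\preceq\cR_1$. On the rest of $I$, \eqref{model} gives $P'+\alpha P=s+\alpha\beta$, and the same bound follows. We absorb the term $k^{-1/18}\|P\|_{H^1}$ and obtain $\|P\|_{H^1}\preceq\cR$. The bound for $F$ follows from Claim \ref{claim1}, \eqref{Fbound} and $\rho\ge(1-U)^2$.
\end{proof}

We now prove the two claims.

\begin{proof}[Proof of Claim \ref{claim1}]
\textbf{Step 1.} Suppose that $|U(Y)-w_\pm|\ge H$. Test $\eqref{frozen}_1$ with a bump of mass one and width $k^{-1/2}$, supported in $I$ next to $Y$. This gives
\[
|r_\pm(Y)|\lesssim k^{-1/4}\big(\|r\|_{H^1}+\|b\|_{L^2}\big)+k^{-3/4}\|a\|_{L^2}+\|P\|_{L^\infty},
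\]
and therefore
\begin{equation}\label{elliptic}
k^{-1/3}|r_\pm(Y)|\lesssim\cR_1 .
\end{equation}
At $Y=0$ the hypothesis holds for one of the two signs. By the boundary condition, \eqref{elliptic} holds there for both.

\textbf{Step 2.} Fix a sign, and write $w=w_\pm$, $\varrho=\rho_\pm$, $\kappa=|U-w|/\varrho$ and
\[
\tn e=\|\varrho e\|_{L^1}+\|(U-w)e\|_{L^2}.
\]
Note that $\tn e\preceq\|\varrho e\|_{L^2}$, and that $\tn{\int_0^Ye}\preceq\|\varrho e\|_{L^1}$ because $\varrho$ is nonincreasing. In cases (a), (b), (c) respectively we take the test function
\[
\Theta=\frac1d\,\Theta_\zeta\Big(\frac Ud\Big),\qquad\Theta=\frac1d\,S\Big(\frac{U-w}d\Big),\qquad\Theta=\frac1{U-w}.
\]
Lemma \ref{lem-airy} and \eqref{Ubounds} give $|\varrho\,\partial_Y^j\Theta|\preceq(\kappa+k^{-1/3})^{-1-j}$ for $j\le2$, with an additional term $k^{(1+j)/3}e^{-U/2d}$ in case (a). In case (b) we used that $\varrho\sim1-w$ and $d/\varrho\succeq k^{-1/3}$ where $\kappa\le1/4$. In case (c) we have $\kappa\gtrsim k^{-1/5}$. By \eqref{meas},
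\begin{equation}\label{Theta}
\begin{gathered}
\|\varrho\Theta\|_{L^2}\preceq k^{1/6},\qquad\|\varrho\Theta\|_{L^\infty}+\tn{\Theta'}\preceq k^{1/3},\\
\|\varrho\Theta'\|_{L^2}\preceq k^{1/2},\qquad\|\varrho\Theta''\|_{L^1}\preceq k^{2/3}.
\end{gathered}
\end{equation}

Let $q=(U-w)\Theta+imk^{-1}\Theta''-1$. In cases (a) and (b),
\[
q=imk^{-1}\big[(U'^2-\sigma^2)\partial_U^2\Theta+U''\partial_U\Theta\big],\qquad|U'^2-\sigma^2|\preceq\varrho\,|U-\tilde w| .
\]
Thus $\|\varrho q\|_{L^1}\preceq k^{-2/3}+k^{-1/3}|w-\tilde w|$. In case (c), $\|\varrho q\|_{L^1}\preceq k^{-1}\|\kappa^{-3}\|_{L^1}\preceq k^{-3/5}$. In all cases
\begin{equation}\label{resid}
\|\varrho q\|_{L^1}\preceq k^{-8/15}.
\end{equation}

Put $Q=i(Nr)_\pm'+b_\pm$, which lies in $H^1$ by the equation. Multiplying $\eqref{frozen}_1$ by $\Theta$ and integrating by parts gives
\begin{equation}\label{lagrange}
\int_{Y_1}^Y(r_\pm+\Theta P)=\int_{Y_1}^Y\Big(-qr_\pm+\frac{\Theta a_\pm+\Theta'b_\pm-in\Theta''r_\mp}k\Big)-\frac1k\Big[\Theta Q-i\Theta'(Nr)_\pm\Big]_{Y_1}^Y .
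\end{equation}
By \eqref{Theta} and \eqref{resid}, the terms with $q,a,b$ and the boundary term at $Y$ are $\preceq\cR$ in the norm $\tn\cdot$. For the term with $r_\mp$ we use \eqref{elliptic} where $|U-w|\le H$, and $|\Theta''|\preceq1$ elsewhere.

It remains to choose $Y_1$. In case (a) we take $Y_1=0$. Then $\Theta(0)=0$ and $|\Theta'(0)|\lesssim k^{2/3}$, so \eqref{elliptic} bounds the boundary term. In the other cases we choose $Y_1\in(0,k^{-8/15})$ with $|Q(Y_1)|\le k^{4/15}\|Q\|_{L^2}$. On $[0,Y_1]$ we have $|\Theta|\lesssim k^{1/5}$ and $|\Theta'|\lesssim k^{2/5}$. Hence the boundary term at $Y_1$ and the integral $\int_0^{Y_1}(r_\pm+\Theta P)$ are both $\lesssim\cR_1$. We have proved
\begin{equation}\label{step2}
\tn{\textstyle\int_0^Y(r_\pm+\Theta P)}\preceq\cR_1 .
\end{equation}

\textbf{Step 3.} We show that
\begin{equation}\label{step3}
\Big\|\varrho\Big(\int_0^Y\Theta P-\cI P\Big)\Big\|_{L^2}\preceq k^{-1/18}\|P\|_{H^1}.
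\end{equation}
In case (c) the left side vanishes. Otherwise normalize $\|P\|_{H^1}=1$, extend $P$ beyond $I$ by a constant, and write $P=P(y_c)U'/\sigma+P^\flat$.

In case (b) let $\eta=1-w$ and $\delta_1=d/\eta$, so that $\delta_1\preceq(k\eta)^{-1/3}\lesssim k^{-1/9}$. We have
\[
|P^\flat|\preceq\frac\varrho\eta\,\kappa^{1/2},\qquad\varrho\,\Big|\Theta-\frac1{U-w}\Big|\lesssim\frac1\kappa\min\Big(1,\frac d{|U-w|}\Big).
\]
The product is $\preceq\kappa^{-1/2}\min(1,\delta_1/\kappa)$, and its integral is $\preceq\delta_1^{1/2}$. The other part of $P$ contributes $\sigma^{-1}P(y_c)$ times the increment of $\Sigma(\xi)-\log(\xi-i0)$ between $\xi=-w/d$ and $\xi=(U-w)/d$. This function is $O(\log(1+1/|\xi|))$. After multiplication by $\varrho$, the contribution is $\preceq\log(1+\delta_1/\kappa)+\delta_1/w$, whose $L^2$ norm is $\preceq k^{-1/18}$.

In case (a), $\varrho=1$ and $|P^\flat|\preceq U^{1/2}$. Also $\|\Theta\|_{L^1}\preceq1$, and $|\Theta-1/U|\lesssim k^{-1/5}U^{-2}$ for $U\ge2k^{-1/5}$. So $P^\flat$ contributes $\preceq k^{-1/10}$. For the other part,
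\[
\int_0^Y\Theta U'-K(\zeta)-\log\frac Ud=\Sigma\Big(\frac{U-w}d\Big)-\log\frac Ud+\int_{U/d}^\infty B_\zeta .
\]
This is $O(k^{-1/5}/U)$ for $U\ge2k^{-1/5}$ and $O(|\log U|)$ otherwise, so its $L^2$ norm is $\preceq k^{-1/10}$. This proves \eqref{step3}.

Finally, $2HF=\int_0^Y(r_+-r_-)$. By \eqref{step2} and \eqref{step3},
\[
F=\frac h{2H}\cF P+e,\qquad\|\rho e\|_{L^1}+\|De\|_{L^2}\preceq\cR_1 .
\]
Moreover $|h-2H|\le k^{-1/5}$, $|D-\tD|\lesssim k^{-1/5}\rho$, and $\|\rho\cF P\|_{L^2}\preceq\|P\|_{H^1}$ by \eqref{Fbound}. The claim now follows from the last line of \eqref{frozen}.
\end{proof}

For Claim \ref{claim2} we need to compare the pressures at the two critical layers.

\begin{lemm}\label{lem-key}
Suppose that both levels are interior, with critical points $y_1<y_2$ in $I$. Then $|P_0(y_2)|\ge|P_0(y_1)|$.
\end{lemm}

\begin{proof}
After an affine change of $U$ and a rescaling of $Y,\alpha,F_0,P_0$, we may assume that
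\[
\tD=U^2-1,\qquad U(y_1)=-1,\qquad U(y_2)=1,\qquad U'(y_1)=1,\qquad P_0(y_1)=1 .
\]
On $[0,y_1)$ the solution is real, $F_0\le0$, and $P_0$ is positive and increasing. On $(y_1,y_2)$ we use the variable
\[
u=\mathrm{p.v.}\int_0^Y\frac{d\tilde Y}{1-U^2}\in\bR .
\]
By concavity, $(1/U'-1)/(1-U^2)\ge0$ on both sides of $y_1$. Hence
\begin{equation}\label{u-lower}
u\ge\mathrm{p.v.}\int_{U(0)}^U\frac{dw}{1-w^2}\ge\mathrm{p.v.}\int_{-\infty}^U\frac{dw}{1-w^2}=\artanh U .
\end{equation}
We have $\partial_uF_0=P_0$ and $\partial_u^2F_0=\alpha^2\tD^2F_0$. By the definition of $\cF$,
\[
\lim_{u\to-\infty}(F_0-u)=\beta_0+\frac{i\pi}2,\qquad\beta_0=\int_0^{y_1}\frac{1-P_0}\tD\,dY\ge0 .
\]

Let $f$ solve $f_{uu}=\alpha^2\tD^2f$ with $f\to1$ as $u\to+\infty$. Let $\mathfrak a$ be the total mass of the measure $d\mathfrak m=\alpha^2\tD^2f\,du$. Then $f\ge1$ and $0\le-f_u\le\mathfrak a$. As $u\to-\infty$ we have $-f_u\to\mathfrak a$ and $f-uf_u\to1+\int u\,d\mathfrak m$. Evaluating the Wronskian of $f$ and $F_0$ at both ends gives
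\[
P_0(y_2)=1+\int u\,d\mathfrak m+\Big(\beta_0+\frac{i\pi}2\Big)\mathfrak a .
\]
If $\mathfrak a\ge2/\pi$, the imaginary part alone proves the lemma. So let $\mathfrak a<2/\pi$. Using $\xi^2\ge2\xi-1$ for the real part, we find
\[
|P_0(y_2)|^2\ge1+2\int v\,d\mathfrak m,\qquad v:=u+\frac{\pi^2\mathfrak a}8 .
\]

Let $f_*$ and $\sigma_*$ be the values of $f$ and $U'$ where $v=0$. For $v\ge0$ we have $f_*\le f(1+\mathfrak av)$, and for $v\le0$ we have $f\le f_*(1-\mathfrak av)$. Thus $vf\ge f_*\psi(v)$, where
\[
\psi(v)=\frac v{1+\mathfrak av}\quad(v\ge0),\qquad\psi(v)=v-\mathfrak av^2\quad(v\le0).
\]
The function $\psi$ is increasing, and $\psi(v)\ge v-\mathfrak av^2$ on $\bR$. By concavity, $vf/U'\ge vf/\sigma_*$. With $w=U$ we have $d\mathfrak m=\alpha^2(1-w^2)f\,dw/U'$. Therefore \eqref{u-lower} gives
\[
\frac{\sigma_*}{\alpha^2f_*}\int v\,d\mathfrak m\ge\int_{-1}^1\psi\Big(\artanh w+\frac{\pi^2\mathfrak a}8\Big)(1-w^2)\,dw\ge\frac{4\mathfrak a}3\Big[\frac{\pi^2}8-\Big(\frac{\pi^2\mathfrak a}8\Big)^2-\frac{\pi^2-6}{12}\Big],
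\]
where we used $\int_{-1}^1(1-w^2)\artanh^2w\,dw=(\pi^2-6)/9$. Since $\mathfrak a<2/\pi$, the bracket exceeds $(24-\pi^2)/48>0$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim2}]
Put $\Phi=\im(F_0\bar P_0)$ and $\Psi=-\operatorname{sgn}(\tD)\re(F_0\bar P_0)$. Between zeros of $\tD$,
\begin{equation}\label{mono}
\Phi'=0,\quad\Psi'=\frac{|P_0|^2}{|\tD|}+\alpha^2|\tD||F_0|^2,\quad(|P_0|^2)'=2\alpha^2|\tD|\Psi,\quad(|F_0|^2)'=\frac{2\Psi}{|\tD|}.
\end{equation}
So $|P_0|$ and $|F_0|$ both decrease while $\Psi<0$, and both increase afterwards. At the critical point $y_c$ of an interior level $w_\pm$,
\begin{equation}\label{jump}
\Phi(y_c+0)-\Phi(y_c-0)=\mp\frac{\pi|P_0(y_c)|^2}{hU'(y_c)} .
\end{equation}

\textbf{Step 1: the interval next to the wall.} If there is no wall level, then $F_0(0)=0$. Hence $\Phi=0$ and $\Psi\ge0$ up to the first critical point.

Suppose that $w_\pm$ is a wall level. Then $\Phi=\mp\im K(\zeta)/(hU'(0))$ near the wall. By \eqref{hombound}, $P_0=1+o(1)$ on $[0,k^{-1/10}]$. At $Y=k^{-1/10}$ we have
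\[
hU'(0)F_0=\mp\big(\log(U/d)+K(\zeta)+o(1)\big).
\]
Since $d(1+|\zeta|)\lesssim k^{-1/5}$, Lemma \ref{lem-airy} shows that the bracket has real part at least $\frac1{10}\log k-C$ and bounded imaginary part. Also $\operatorname{sgn}\tD=\pm1$ there. Hence $\Psi>0$ from this point up to the next critical point.

\textbf{Step 2: crossing an interior critical point.} Suppose that
\begin{equation}\label{cross}
|P_0(y_c)|\succeq P^*(y_c),\qquad|\Phi(y_c+0)|\gtrsim|P_0(y_c)|^2/U'(y_c).
\end{equation}
Take $\tau=M^{-C}$ so small that $[y_c,y_c+\tau]$ does not meet $I_\infty^\circ$ and, by \eqref{hombound}, $|P_0|\sim|P_0(y_c)|$ on its intersection with $I$. If $y_c+\tau\in I$, then \eqref{hombound} gives $|F_0(y_c+\tau)|\preceq|P_0(y_c)|/U'(y_c)$. Beyond this point, as long as $\Psi<0$, both $|F_0|$ and $|P_0|$ decrease, and so
\begin{equation}\label{dip}
|P_0|\ge|\Phi|/|F_0|\succeq|P_0(y_c)|,\qquad|\Phi|\succeq|F_0||P_0| .
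\end{equation}
Once $\Psi\ge0$, $|P_0|$ increases. Thus $|P_0|\succeq P^*$ up to the next critical point or the end of $I$.

\textbf{Step 3: verification of \eqref{cross}.} Its first part follows successively from Steps 1 and 2. Its second part is immediate from \eqref{jump} if $\Phi(y_c-0)=0$. In the remaining case $y_c=y_2$ belongs to $w_+$, and $w_-$ is an interior or a wall level. Correspondingly,
\[
-\frac h\pi\Phi(y_2+0)=\frac{|P_0(y_2)|^2}{U'(y_2)}-\frac{|P_0(y_1)|^2}{U'(y_1)}\qquad\text{or}\qquad-\frac h\pi\Phi(y_2+0)=\frac{|P_0(y_2)|^2}{U'(y_2)}-\frac{\im K(\zeta)}{\pi U'(0)} .
\]
In the first case we use Lemma \ref{lem-key}. In the second we use $|P_0(y_2)|\ge1-o(1)$ and $\im K\le\pi\Gamma_*$. By \eqref{ratio}, the right side is $\gtrsim|P_0(y_2)|^2/U'(y_2)$ in both cases. This proves the first assertion of the claim.

Finally, consider $Z=F_0/P_0$ at a point of $I_\infty^\circ$. If $\Psi\ge0$, then $\re(\tD Z)\le0$ and $|1-\alpha\tD Z|\ge1$. If $\Psi<0$, then $|1-\alpha\tD Z|\ge|\im Z|/|Z|\succeq1$ by \eqref{dip}.
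\end{proof}

\subsection{Estimate of the flux}

We return to the time-dependent problem. Extend $U$ to $t\in\bR$ by its values at $t=0$ and $t=T$; only Lipschitz regularity in time will be used. Let $\mathsf c=ik^{-1}\partial_t$, so that $\mathsf ce^{-ikct}=ce^{-ikct}$. Suppose that $\theta$ is smooth with compactly supported derivative, and that $\mathcal T(t)$ is a bounded Lipschitz family of operators between Hilbert spaces. Young's inequality for the kernel of the commutator gives
\begin{equation}\label{comm}
\|[\theta(\mathsf c),\mathcal T]\|_{L^2_t\to L^2_t}\lesssim k^{-1}\operatorname{Lip}(\mathcal T).
\end{equation}

Let $C_0=2+\sup\|\cB\|$ and $|c_0|\le C_0$. Fix $\delta_0\ll\min(1,\vartheta H)$. There is an admissible $V$ such that $V_w=1$ within distance $4\delta_0$ of $\{0,1,c_0-H,c_0+H\}$: it suffices to let $V_w$ be a cutoff function of this neighborhood.

\begin{prop}\label{prop-flux}
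Assume \eqref{ratio}. Let $\phi$ solve \eqref{abs} on $\bR$, with $\mathsf c$-spectrum in $[c_0-\delta_0,c_0+\delta_0]$. For fixed $\gamma$ and large $k$,
\[
k\int_\bR|\cQ_V|\,dt\le C_\gamma k^{-\varsigma}\cN^2,\qquad\cN:=\|\phi\|_{L^2_t\cV}+\|g\|_{L^2_t\cX}.
\]
\end{prop}

\begin{proof}
\textbf{Case 1: $\alpha\ge k^\varsigma$.} In this case unmarked norms are in $L^2(\bR\times\bR_+)$, and $z_\pm=(\phi_\pm',\alpha\phi_\pm)$. Let $\chi=\chi(U)$ and $\tilde\chi=\tilde\chi(U)$ be cutoffs with compact support in one component of
\[
\{w\in(0,1):|w-c_0-H|>3\delta_0,\ |w-c_0+H|>3\delta_0\},
\]
with $\tilde\chi=1$ on the support of $\chi$. By \eqref{comm},
\[
\|\chi(\mathsf c-c_0)z_\pm\|\le2\delta_0\|\chi z_\pm\|+Ck^{-1}\cN,
\]
and likewise for $\tilde\chi$. Let $\omega$ be supported where $\tilde\chi=1$, with $\omega$ and $\omega'$ bounded. Express $P$ by $\eqref{sys}_1$, and integrate the dissipative term once by parts. Since $|\phi|\le|z|/\alpha$ and $\|\phi\|_\cX\le\|\phi\|_\cV/\alpha$, we get
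\begin{equation}\label{Pweak}
\int_\bR\Big|\int_0^\infty\omega P\bar\phi_\pm\,dY\Big|dt\lesssim\alpha^{-1}\big(\|\tilde\chi z\|^2+k^{-1}\cN^2\big).
\end{equation}
Now test the first two equations of \eqref{sys} with $\chi^2\bar\phi_\pm'/ik$ and $\alpha^2\chi^2\bar\phi_\pm/ik$. The real part of the sum is
\[
\re\big\langle(U\mp H-\mathsf c)z_\pm,\chi^2z_\pm\big\rangle=\re\iint\big(\chi^2U'\phi_\mp\bar\phi_\pm'+(\chi^2)'P\bar\phi_\pm\big)+O(k^{-1}\cN^2).
\]
The left side has modulus at least $\delta_0\|\chi z_\pm\|^2-Ck^{-1}\cN^2$. Hence
\[
\|\chi z\|^2\lesssim\alpha^{-1}\|\tilde\chi z\|^2+k^{-1}\cN^2 .
\]
Iterating $\lceil1/\varsigma\rceil$ times with nested cutoffs, we find $\|\chi z\|^2\lesssim k^{-1}\cN^2$ for every such $\chi$. The function $1-V_w$ has compact support in the union of the components, so \eqref{Pweak} proves the assertion.

\textbf{Case 2: $\alpha\le k^\varsigma$.} We freeze the profile on short time intervals. As in Crocco's transformation, we follow the level sets of $U$, so that the large transport term produces no error.

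Let $\ell=k^{-1/30}$ and $t_j=j\ell$. Choose $\chi_j(t)$ supported in $|t-t_j|\le\ell$, with $\sum\chi_j^2=1$ and $|\partial_t\chi_j|\lesssim1/\ell$. Write $U_j=U(t_j,\cdot)$, and let $I_j$ be the corresponding interval $I$. For $\xi\in I_j$ define $\cY(t,\xi)$ by $U(t,\cY)=U_j(\xi)$, and put $J=\partial_\xi\cY$. The map $\cY$ is the flow of $-\partial_tU/U'$. By \eqref{assU}, on the support of $\chi_j$,
\[
|J-1|+|\partial_\xi J|\preceq\ell,\qquad|\partial_t\cY|+|\partial_tJ|+|\partial_t\partial_\xi J|\preceq1 .
\]
Define
\[
(r_j,P_j)=\chi_jJ\,(r,P)\circ\cY,\qquad(F_j,W_j,\phi_j)=\chi_j\,(F,W,\phi)\circ\cY .
\]
Let $\cN_j$ denote $\cN$ restricted to $|t-t_j|\le\ell$. We check that the Fourier transforms in time of these functions satisfy \eqref{frozen} for $|c|\le2C_0$. In this verification, errors are measured in $L^2(\bR\times I_j)$.

The second line of \eqref{frozen} holds exactly. For the first line, compose the equation for $r_\pm$ with $\cY$ and multiply it by $\chi_jJ$. We use
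\[
(\partial_tr)\circ\cY=\partial_t(r\circ\cY)-\partial_t\cY\;r'\circ\cY,\qquad J\,r''\circ\cY=\partial_\xi(r'\circ\cY).
\]
The difference $\chi_j\,r'\circ\cY-\partial_\xi r_j$ has norm $\preceq\ell\cN_j$. So $\eqref{frozen}_1$ holds with $\|a\|\preceq\ell^{-1}\cN_j$ and $\|b\|\preceq\ell\cN_j$. Similarly, $\eqref{sys}_2$ and the equation for $F$ give
\[
W_j=(U_j-H-\mathsf c)\phi_{j,+},\qquad\phi_{j,+}=(U_j+H-\mathsf c)F_j,
\]
up to errors $\preceq(k\ell)^{-1}\cN_j$. The same bound follows for $e_1$ on $|c|\le2C_0$. By \eqref{PW}, $\|e_2\|\preceq\ell\|P_j\|_{L^2_tH^1}$. By \eqref{tail}, on $I_\infty$ we have $|P-\alpha W|\lesssim\|U'\|_{L^2(Y,\infty)}\|\phi\|_\cX\preceq k^{-2/3}\|\phi\|_\cX$. Hence $\|e_3\|\preceq k^{-2/3}\cN_j+\ell\|P_j\|_{L^2_tH^1}$.

Let $\theta$ be a cutoff supported in $|c|\le2C_0$ and equal to $1$ for $|c|\le C_0+1$. We apply Proposition \ref{prop-frozen}, the embedding $L^1(I_j)\subset H^1(I_j)^*$ and Plancherel's theorem:
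\begin{equation}\label{low}
\|\theta(\mathsf c)P_j\|_{L^2_tH^1}+\|\theta(\mathsf c)(1-U_j)^2F_j\|_{L^2_t(H^1)^*}\preceq k^{-8/15}\cN_j+\ell\|P_j\|_{L^2_tH^1}.
\end{equation}

The other frequencies are negligible. To see this, work on a strip $0\le Y\le C\log k$ containing all the $I_j$. There $\eqref{sys}_2$ and the spectral localization of $\phi$ give $\|W\|_{L^2_tL^2}\preceq\cN$. By \eqref{PW}, $W$ and $\phi$ control $P'$ and a smooth average of $P$, and then $P''$. Hence $\|P\|_{L^2_tH^2}\preceq\cN$. Applying $1-\theta(\mathsf c)$ to the same equations, and using \eqref{comm} and $\theta(\mathsf c)\phi=\phi$, we get $\|(1-\theta(\mathsf c))P\|_{L^2_tH^1}\preceq k^{-1}\cN$.

The maps $P\mapsto(P_j)_j$ and $F\mapsto(F_j)_j$, from $H^2$ to $\bigoplus_jH^1(I_j)$, have Lipschitz constants $\preceq1/\ell$ in time. So \eqref{comm} yields
\[
\sum_j\|(1-\theta(\mathsf c))(P_j,F_j)\|_{L^2_tH^1}^2\preceq(k\ell)^{-2}\cN^2 .
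\]
We add the squares of \eqref{low} and absorb the last term, to obtain
\[
\sum_j\Big(\|P_j\|_{L^2_tH^1}^2+\|(1-U_j)^2F_j\|_{L^2_t(H^1)^*}^2\Big)\preceq k^{-16/15}\cN^2 .
\]
Finally, $\cQ_V=\sum_j\int(1-V_w(U_j))U_j'J^{-1}P_j\bar F_j\,d\xi$, and $1-V_w$ vanishes near $w=1$. Therefore $k\int|\cQ_V|dt\preceq k^{-1/15}\cN^2$, which completes the proof.
\end{proof}

\subsection{Uniform stability}\label{sec-stable}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
For bounded $k$ the result follows from \eqref{basic}, so let $k$ be large.

\textbf{Step 1.} We prove that, for a suitable fixed $\gamma$, every solution of \eqref{abs} on $\bR$ satisfies
\begin{equation}\label{apriori}
\|\phi\|_{L^\infty_t\cX}+\|\phi\|_{L^2_t\cV}\lesssim\|g\|_{L^2_t\cX}.
\end{equation}
Take a finite partition of unity $\sum\theta_l(c)=1$. Two of its members are supported in $c\ge C_0-1$ and $c\le1-C_0$, and the others in intervals as in Proposition \ref{prop-flux}. By \eqref{comm}, $\phi^l=\theta_l(\mathsf c)\phi$ solves \eqref{abs} with a source $g^l$ such that $\|g^l\|\le C(\|g\|+\|\phi\|)$. Here unmarked norms are in $L^2_t\cX$.

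For the two unbounded pieces, the imaginary part of the product of \eqref{abs} with $\phi^l$ gives $k\|\phi^l\|\le\|g^l\|$, and we insert this in \eqref{basic}. For the other pieces we use Lemma \ref{lem-energy} and Proposition \ref{prop-flux}. For large $\gamma$ and $k\ge k_0(\gamma)$, both arguments give
\[
\|\phi^l\|_{L^\infty_t\cX}^2+\gamma\|\phi^l\|^2+\|\phi^l\|_{L^2_t\cV}^2\le C\big(\|g\|^2+\|\phi\|^2\big),
\]
with $C$ independent of $\gamma$. Summing over $l$ and fixing $\gamma$ large proves \eqref{apriori}.

\textbf{Step 2.} An estimate on the whole time axis does not by itself exclude growing solutions. We must show that $\mathcal L_H=\partial_t+\gamma+\cA+ik\cB$ has a \emph{causal} inverse, that is, one which preserves the property of vanishing on a half line $t<s$.

For the field strength $H_1$ this follows from Lemma \ref{lem-energy} with $V(w)=w$, applied to the forward Cauchy problem. The difference $\mathcal L_H-\mathcal L_{\tilde H}$ is local in time and has norm at most $k|H-\tilde H|$. Moreover, \eqref{apriori} is uniform on $[H,H_1]$. The Neumann series therefore carries the causal inverse from $H_1$ down to $H$ in finitely many steps of size $\sim1/k$. By uniqueness for the Cauchy problem, \eqref{apriori} now proves the theorem when $\phi(0)=0$.

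\textbf{Step 3.} For general data, let $\phi^0$ be the homogeneous solution with $\phi^0(0)=\phi(0)$. It satisfies the desired bound on $[0,1/k]$ by \eqref{basic}. Let $\chi$ be a cutoff with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$. Then $\phi-\chi(kt)\phi^0$ vanishes initially, and its additional source has $L^2_t\cX$ norm $\lesssim k^{1/2}\|\phi(0)\|_\cX$. Step 2 applies to it.
\end{proof}

\subsection{Instability below the threshold}

\begin{proof}[Proof of Theorem \ref{thm-unstable}]
Here $H<1/2$ and $1<\Gamma:=\Gamma(t_0)<\Gamma_*$. In Steps 1--3, $U=U(t_0,\cdot)$, $\sigma=U'(0)$ and $d=(m\sigma^2/k)^{1/3}$.

By Lemma \ref{lem-airy}, $\im K$ takes values on both sides of $\pi\Gamma$ on the real axis, and hence on a line slightly above it. So there is $\zeta_0$ with $\im\zeta_0>0$ and $\im K(\zeta_0)=\pi\Gamma$. Choose a closed disc $\mathbb D$ in the open upper half plane, centered at $\zeta_0$, in which $K-K(\zeta_0)$ has no other zero. For $\zeta\in\mathbb D$ we study
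\begin{equation}\label{res}
(\lambda+\cA+ik\cB(t_0))\phi=g,\qquad\lambda=-ikc,\qquad c=H+d\zeta .
\end{equation}
Note that $\re\lambda\sim k^{2/3}$. For $\alpha\le1$, \eqref{sys}--\eqref{hardy} show that \eqref{frozen} holds with $a=-i(f-\alpha^2Nr)$, $b=e_2=0$ and
\begin{equation}\label{Rres}
\cR\preceq k^{-8/15}\|\phi\|_\cV+k^{-5/6}\|g\|_\cX .
\end{equation}
We treat $w_-=d\zeta$ as a wall level, and $w_+=2H+d\zeta$ as an interior level with $\tilde w_+=2H$ and $y_c=Y_H$. Thus $\tD=U(U-2H)$ and $\rho\sim1$. Claim \ref{claim1} remains valid with the same proof. Indeed, $D-\tD=O(k^{-1/3})$, and the arguments of $S$ and $\Sigma$ are only shifted by bounded complex numbers. Such shifts preserve the derivative bounds and the estimates $S(\xi)-1/\xi=O(\xi^{-2})$ and $\Sigma(\xi)-\log(\xi-i0)=O(1/|\xi|)$ used there.

\textbf{Step 1: choice of $\alpha$.} On $[Y_H+1,\infty)$ the function $\tD$ is positive and increases to $1-2H$. For solutions of $F_1'=-P_1/\tD$, $P_1'=-\alpha^2\tD F_1$, the quotient $\Xi=P_1/F_1$ satisfies $\Xi'=\Xi^2/\tD-\alpha^2\tD$. The region
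\begin{equation}\label{ricc}
\alpha\tD\le\Xi\le\alpha(1-2H)
\end{equation}
is invariant for decreasing $Y$, so it contains a solution on this half line. We take the one obtained from $\Xi=\alpha(1-2H)$ at the right end of $I$; only its values on $I$ will be used. Normalize $P_1(Y_H+1)=1$. Then $F_1,P_1$ are positive beyond $Y_H+1$, with $-\alpha\le P_1'/P_1\le0$ and $F_1(Y_H+1)\sim1/\alpha$.

Continue this solution to the wall, using the matching rule of $\cF$ at $Y_H$. For small $\alpha$, on $[0,Y_H+1]$,
\[
P_1=1+O(\alpha),\qquad F_1=F_1(Y_H+1)+O(1+|\log\tilde\kappa|).
\]
Define $\Lambda(\alpha)$ by $2H\sigma F_1=P_1(0)(\log U+\Lambda)+o(1)$ as $Y\to0$. It is continuous in $\alpha$, and $\re\Lambda\sim1/\alpha$ uniformly in $k$. The flux $\im(F_1\bar P_1)$ vanishes beyond $Y_H$. By \eqref{jump},
\[
\im\Lambda=\pi\Gamma\,|P_1(Y_H)/P_1(0)|^2=\pi\Gamma+O(\alpha).
\]
Choose $\alpha=\alpha_k\sim1/\log k$ such that $\re\Lambda=\re K(\zeta_0)-\log d$. Then
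\[
\mathcal E(\zeta):=K(\zeta)-\log d-\Lambda=K(\zeta)-K(\zeta_0)+O(\alpha).
\]
Hence $|\mathcal E|\gtrsim1$ on $\partial\mathbb D$, and by Rouch\'e's theorem $\mathcal E$ has a zero $\zeta_k\to\zeta_0$. Since $\alpha|I|\lesssim1$, we also have $|P_1|\sim1$ on $I$ and $\|F_1\|_{L^2(I)}\preceq1$.

\textbf{Step 2: the resolvent on $\partial\mathbb D$.} The Wronskian $\cW=P_1\cF P-F_1P$ satisfies \eqref{wron} with $(F_1,P_1)$ in place of $(F_0,P_0)$. On $I_\infty$ we have $\cW=F_1\big((\Xi-\alpha\tD)\cF P-\beta\big)$, and $|\Xi-\alpha\tD|\lesssim k^{-2/3}$ by \eqref{ricc}. Therefore
\begin{equation}\label{W1}
\|\cW\|_{L^\infty(I)}\preceq\cR_1,\qquad\text{while}\qquad\cW(0)=\frac{P_1(0)P(0)}{2H\sigma}\,\mathcal E(\zeta).
\end{equation}
For $\zeta\in\partial\mathbb D$ this bounds $P(0)$. Integrating \eqref{wron} forwards, we obtain $\|P\|_{H^1(I)}+\|F\|_{L^1(I)}\preceq\cR$ as before.

Apply Lemma \ref{lem-energy} to $e^{it\im\lambda}\phi$, with $\gamma=\re\lambda$ and with $V_w=1$ near $w=1$. It gives $k^{2/3}\|\phi\|_\cX^2+\|\phi\|_\cV^2\preceq\|g\|_\cX\|\phi\|_\cX+k\cR^2$. By \eqref{Rres},
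\begin{equation}\label{resest}
k^{2/3}\|\phi\|_\cX+k^{1/3}\|\phi\|_\cV+k^{5/6}\|P\|_{H^1(I)}\preceq\|g\|_\cX\qquad(\zeta\in\partial\mathbb D).
\end{equation}
The operator in \eqref{res} is a relatively compact perturbation of the one with $U\equiv1$, which is invertible for $\re\lambda>0$. It is thus Fredholm of index zero on $\mathbb D$, and invertible on $\partial\mathbb D$.

\textbf{Step 3: existence of an eigenvalue.} Suppose that there is none for $\zeta\in\mathbb D$. By the maximum principle, \eqref{resest} then holds at $\zeta_k$. Since $\Theta_{\zeta_0}$ is not constant, there is $\omega\in C_c^\infty(0,\infty)$ with $\int\omega=0$ and $\int\omega\Theta_{\zeta_0}\ne0$. Take $g_+=0$ and $g_-'=d^{-1/2}\omega(\sigma Y/d)$, so that $\|g\|_\cX\sim1$.

We repeat the proof of Claim \ref{claim1}, keeping in \eqref{lagrange} the term $(ik)^{-1}\int_0^Y\Theta g_-'$. For $Y\ge Cd$ it is a constant $e_0$, with
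\[
|e_0|\sim k^{-1}d^{-1/2}\sim k^{-5/6},
\]
and it differs from $e_0$ by $O(k^{-1})$ in $L^2$. The contribution of $g'$ to \eqref{elliptic} is $O(k^{-13/12})$. The remaining part of $a$ has norm $\preceq k^{-1/3}$. By \eqref{resest}, all other errors are $\preceq k^{-13/15}$.

So Claim \ref{claim1} and the bound in \eqref{W1} hold with $\cF P-e_0/2H$ in place of $\cF P$, and $k^{-13/15}$ in place of $\cR_1$. Since $\mathcal E(\zeta_k)=0$, the Wronskian at the wall is now $-P_1(0)e_0/2H$. We get $k^{-5/6}\preceq k^{-13/15}$, a contradiction.

\textbf{Step 4: the time-dependent problem.} Let $\phi_*$ be a unit eigenvector from Step 3, and let $\mathcal C$ be the image of $\partial\mathbb D$ in the $\lambda$-plane. For $t_1:=t_0-k^{-1/2}\le t\le t_0$ we have $k\|\cB(t)-\cB(t_0)\|\lesssim k^{1/2}$. By \eqref{resest}, $R_0=(\lambda+\cA+ik\cB(t))^{-1}$ exists on $\mathcal C$, and $\|R_0\|\preceq k^{-2/3}$.

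Put $R_{l+1}=-R_0\partial_tR_l$. Up to powers of $\log k$, each time derivative costs a factor $k^{1/3}$, so $\partial_t^iR_l$ has norm $O(k^{(i-l-2)/3})$. For a fixed $j$ define
\[
\phi(t)=\frac1{2\pi i}\oint_{\mathcal C}e^{\lambda(t-t_0)}\sum_{l=0}^jR_l(t,\lambda)\phi_*\,d\lambda .
\]
Since the integral of $e^{\lambda(t-t_0)}$ over $\mathcal C$ vanishes,
\[
(\partial_t+\cA+ik\cB(t))\phi=\frac1{2\pi i}\oint_{\mathcal C}e^{\lambda(t-t_0)}\partial_tR_j\phi_*\,d\lambda=O\big(k^{(2-j)/3}\big)\qquad\text{on }[t_1,t_0].
\]
The residue theorem gives $\phi(t_0)=\phi_*+o(1)$, whereas $\|\phi(t_1)\|_\cX\lesssim\exp(-k^{1/6}/C)$. By Duhamel's formula,
\[
\sup_{t_1\le s\le t_0}\|\mathcal S_k(t_0,s)\|\gtrsim k^{(j-2)/3}.
\]
As $j$ is arbitrary, the theorem follows.
\end{proof}

\section{Stability and instability for the original problem}\label{original}

\begin{proof}[Proof of Theorem \ref{main}]
For a mode $k\ge1$, the quantities $\|\mathbf z\|_{L^2}^2$ and $\|\mathbf z\|_{L^2}^2+\ep\|\nabla\mathbf z\|_{L^2}^2$ are comparable to $\sqrt\ep\|\phi\|_\cX^2$ and $\sqrt\ep\|\phi\|_\cV^2$. Part (2) is therefore Theorem \ref{thm-unstable} with $\ep_k=(\alpha_k/k)^2$.

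For part (1), negative modes are obtained by conjugation, and the zero mode solves heat equations. Summing the estimate of Theorem \ref{thm-stable} over the modes gives \eqref{lin-est}.

By Hardy's inequality, $\|\ep^{-1/2}U'(v_2,b_2)\|_{L^2}\lesssim\|\nabla\mathbf z\|_{L^2}$. Testing \eqref{lin} with the Stokes operator applied to $\mathbf z$, we obtain
\begin{equation}\label{H1}
\ep^2\sup_{[0,T]}\|\nabla\mathbf z\|_{L^2}^2\lesssim\ep^2\|\nabla\mathbf z(0)\|_{L^2}^2+\ep\int_0^T\big(\|\nabla\mathbf z\|_{L^2}^2+\|\mathbf f\|_{L^2}^2\big)dt .
\end{equation}
Write $\|\cdot\|_*=\|\langle\partial_x\rangle\cdot\|_{L^2}$ and
\[
\|\mathbf z\|_{\mathcal Z}=\sup_{[0,T]}\big(\|\mathbf z\|_*+\ep\|\nabla\mathbf z\|_*\big)+\Big(\ep\int_0^T\|\nabla\mathbf z\|_*^2dt\Big)^{1/2}.
\]
Since $\partial_x$ commutes with \eqref{lin}, the estimates \eqref{lin-est} and \eqref{H1} give
\[
\|\mathbf z\|_{\mathcal Z}\le C\|\mathbf z(0)\|_{H^2}+C\Big(\int_0^T\|\mathbf f\|_*^2dt\Big)^{1/2}.
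\]

The nonlinear perturbation solves \eqref{lin} with $\mathbf f_1$ equal to the Leray projection of $\mathbf b\cdot\nabla\mathbf b-\mathbf v\cdot\nabla\mathbf v$, and with $\mathbf f_2=\mathbf b\cdot\nabla\mathbf v-\mathbf v\cdot\nabla\mathbf b$. Both are divergence-free and tangent to the wall. We have
\[
\|\mathbf z\|_{L^\infty}\lesssim\|\mathbf z\|_{L^\infty_yH^1_x}\lesssim\|\mathbf z\|_*^{1/2}\|\partial_y\mathbf z\|_*^{1/2}\le\ep^{-1/2}\|\mathbf z\|_{\mathcal Z}.
\]
As $H^1(\bT)$ is an algebra, it follows that
\[
\Big(\int_0^T\|\mathbf z\otimes\nabla\tilde{\mathbf z}\|_*^2dt\Big)^{1/2}\le C\ep^{-1}\|\mathbf z\|_{\mathcal Z}\|\tilde{\mathbf z}\|_{\mathcal Z}.
\]
If $\|\mathbf z_0\|_{H^2}\le\delta\ep$ and $\delta$ is small, the contraction principle gives a solution with $\|\mathbf z\|_{\mathcal Z}\le C\|\mathbf z_0\|_{H^2}$. In two dimensions it is the only solution in the energy class. This proves \eqref{nonlin-est}.
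\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
The layers $U_L$ and their finite convex combinations satisfy \eqref{assU}. For $U_L$ we have $\Gamma(t)=\exp\big((\erf^{-1}(2H))^2\big)$ when $H<1/2$, which gives (1).

For $U=HU_1+(1-H)U_L$, the wall shear is at least $H/\sqrt{\pi\mu(T+1)}$. At $Y_H$ we have $(1-H)U_L\ge H$, so $Y_H\gtrsim\sqrt L$. Hence $U'(t,Y_H)\to0$ as $L\to\infty$, uniformly on $[0,T]$. Thus $\Gamma>\Gamma_*$ on $[0,T]$ for large $L$.
\end{proof}

\end{document}
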